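\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\fS}{\mathfrak{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Multidimensional polynomial configurations in the primes]{Multidimensional polynomial configurations in the primes with small shifted prime steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

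\begin{document}
\begin{abstract}
Let $\calP$ be the set of primes. We prove the multidimensional polynomial Szemer\'edi theorem of Bergelson and Leibman for subsets of $\calP^d$ of positive relative density, with no restriction on the configuration. Among the primes up to $N$, the step can be taken to be a shifted prime of size at most $\log^L N$, where $L$ does not depend on the density. The number of configurations has the expected order of magnitude.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{History and statement of the result}
Szemer\'edi's theorem \cite{Sz} on arithmetic progressions was extended to $\Z^d$ by Furstenberg and Katznelson \cite{FK}, and to polynomials by Bergelson and Leibman \cite{BL}. If $P_1,\dots,P_k\in\Z[y]^d$ vanish at $0$, then every subset of $\Z^d$ of positive upper density contains a configuration
\begin{equation}\label{eq:config}
a+P_1(r),\ \dots,\ a+P_k(r)
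\end{equation}
with step $r\ge1$. Frantzikinakis, Host and Kra \cite{FHK} showed that $r$ may be required to be a shifted prime $p-1$, or $p+1$; see also \cite{BLZ,WZ}.

Let $\calP$ be the set of primes, and consider relatively dense subsets of $\calP^d$. When $d=1$, they contain \eqref{eq:config} by the theorems of Green and Tao \cite{GT08} and of Tao and Ziegler \cite{TZ08}. L\^e and Wolf \cite{LW} obtained shifted prime steps. Tao and Ziegler \cite{TZn,TZ18} obtained steps $r\le\log^LN$ among the primes up to $N$, with $L$ independent of the density.

When $d\ge2$, linear configurations were found by Cook, Magyar and Titichetrakun \cite{CMT}, Tao and Ziegler \cite{TZ15}, and Fox and Zhao \cite{FZ}. Le and L\^e \cite{LL} proved that their step can be a shifted prime. For nonlinear configurations the closest result is due to Lott, Magyar, Petridis and Pintz \cite{LMPP}. They obtain $r\le\log^LN$ when each $P_j$ is a scalar polynomial times a vector and the configuration is in \emph{general position}. This means that every coordinate of every difference $P_j-P_{j'}$ has the same degree as $P_j-P_{j'}$ itself. They expect that this hypothesis can be removed, at least if the bound on $r$ is given up.

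We remove the hypothesis, keep the bound on the step, and make the step a shifted prime. Write $P_{j,i}$ for the $i$-th coordinate of $P_j$, and put
\[
\mathcal Q_i=\{P_{1,i},\dots,P_{k,i}\},\qquad \kappa=|\mathcal Q_1|+\dots+|\mathcal Q_d|.
\]

\begin{theorem}\label{thm:main}
Let $P_1,\dots,P_k\in\Z[y]^d$ be distinct, vanish at $0$, and have degree at most $D$, where $D\ge1$. There is $L=L(P_1,\dots,P_k)$ such that for every $\delta>0$ there are $c>0$ and $N_0$ with the following property. Let $N\ge N_0$, let $A\subseteq(\calP\cap[1,N])^d$ satisfy $|A|\ge\delta|\calP\cap[1,N]|^d$, and let $\log^LN\le M\le N^{1/D}$. Then there are at least
\[
c\,\frac{N^d}{\log^\kappa N}\cdot\frac{M}{\log M}
\]
pairs $(a,p)\in\Z^d\times\calP$ with $p\le M$ and $a+P_1(p-1),\dots,a+P_k(p-1)\in A$. The statement also holds for the step $p+1$.
\end{theorem}

In particular, every subset of $\calP^d$ of positive relative upper density contains \eqref{eq:config} with a shifted prime step. For linear $P_j$ this is the main theorem of \cite{LL}. A simple configuration that none of the results above covers is $(a_1,a_2)$, $(a_1+r,a_2)$, $(a_1,a_2+r^2)$. To our knowledge, the bound on the step is new even for corners.

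An upper bound sieve shows that the order of magnitude of the count is best possible, if one ignores the finitely many steps at which two members of some $\mathcal Q_i$ agree. Deleting a point from each configuration, as in \cite{TZn}, then shows that $L\ge\kappa-d$ is necessary. Our $L$ is much larger, and we do not determine its best value. That problem is open even for progressions in $\calP$; see \cite{Shao}.

\subsection{Idea of the proof}
The set $\calP^d$ is not pseudorandom, since points with a common coordinate are strongly correlated. The proofs in \cite{TZ15,FZ} deal with this by counting grids of primes whose size depends on $\delta$. The proof in \cite{CMT} also uses pseudorandomness of an order depending on $\delta$. For polynomial grids the required asymptotics are unknown, and large grids with step at most $\log^LN$ are in any case too rare.

We keep the sampling idea of Fox and Zhao, but we do not look for the grid in the primes. We construct a random subset of an abstract grid which has the same weighted density as $A$, and the same weighted count for each copy of the configuration (Proposition~\ref{prop:model}). The Bergelson--Leibman theorem then applies to this subset. The construction uses a number of correlations of the sieve that depends only on the configuration. This is why $L$ is independent of $\delta$.

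The random subset is built one \emph{flat} at a time, a flat being a set of points on which some coordinates are constant. We must show that different flats are independent once we condition on functions that are invariant in directions leaving the flat. The usual PET induction gives only the directions of leading coefficients, and these may lie inside the flat. In Section~\ref{sec:control} we remove such directions one by one.

Several tools are adapted from earlier work. Section~\ref{sec:pet} uses Bergelson's PET induction \cite{B} in the weighted form of \cite{TZ08}, and the comparison method of \cite{FHK,LW,LL}. Section~\ref{sec:box} extends the densification of Conlon, Fox and Zhao \cite{CFZ} to several layers of weights. It uses the ultraproduct approach to hypergraph regularity \cite{ES,T} and a finite form of Host's magic extensions \cite{H}. Proposition~\ref{prop:conc} is a concatenation theorem in the spirit of \cite{TZc,TZ18,KKL}. The removal of directions is inspired by the seminorm smoothing of Frantzikinakis and Kuca \cite{FKu}.

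After the preliminaries, Section~\ref{sec:main} deduces Theorem~\ref{thm:main} from two propositions. These are proved in Sections~\ref{sec:pet} and~\ref{sec:model}.

\section{Preliminaries}

\subsection{Notation}
We put $[H]=\{1,\dots,\lfloor H\rfloor\}$ and $\e(x)=e^{2\pi ix}$, and we write $\E$ for an average. Let $\Lambda'(n)=\log n$ if $n$ is prime, and $\Lambda'(n)=0$ otherwise.

The integer $N$ tends to infinity along a sequence, and $\log^LN\le M\le N^{1/D}$. The symbol $\lim$ denotes the limit along a fixed nonprincipal ultrafilter. Sets and functions may depend on $N$, and \emph{bounded} means bounded independently of $N$. Polynomials, and the numbers of variables and factors in an expression, are \emph{fixed}, that is, independent of $N$. Polynomials have integer coefficients and, unless stated otherwise, no constant term. A function \emph{omits} a variable if it does not depend on it.

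Let the integer $w$ tend to infinity slowly, and put
\[
W=\prod_{p\le w}p,\qquad q_\lambda=W^{w^\lambda}\quad(\lambda=0,1,2,\dots).
\]
We require that $q_\lambda=\log^{o(1)}N$ for each fixed $\lambda$. For fixed $C$, the ratio $q_{\lambda+1}/q_\lambda^C$ is eventually a multiple of any fixed integer. Let $N'$ be the least multiple of $W$ with $N'\ge N$. Put $X=W\Z/N'\Z$, with representatives in $[0,N')$.

\subsection{The Bergelson--Leibman theorem}
Let $\Omega_K$ be the set of polynomial maps $c_1y+\dots+c_Dy^D$ with $c_1,\dots,c_D\in[K]^d$. A \emph{copy} is a subset of $\Omega_K$ of the form $\{\omega(y)+P_j(ny):j\in[k]\}$, where $\omega$ is a polynomial map and $n\in[K]$. The coefficients of $P_j(ny)$ are polynomials in $n$ vanishing at $0$. So the finitary form of the theorem of \cite{BL}, applied in $\Z^{dD}$, gives the following.

\begin{theorem}\label{thm:BL}
For every $\sigma>0$ there is $K$ such that every subset of $\Omega_K$ of density at least $\sigma$ contains a copy.
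\end{theorem}

\subsection{Polynomial forms condition}
Fix a smooth even function $\chi$ supported on $[-1,1]$, with $\chi(0)\ge1/2$ and $\int_0^1|\chi'|^2=1$. Given $\varepsilon>0$ and $b_1,\dots,b_d\in[W]$ coprime to $W$, define
\[
\nu_i(x)=\frac{\phi(W)}W\,\varepsilon\log N\,\Big(\sum_{m\mid x+b_i}\mu(m)\,\chi\Big(\frac{\log m}{\varepsilon\log N}\Big)\Big)^2\qquad(x\in X).
\]

\begin{proposition}[cf.\ \cite{TZn}]\label{prop:forms}
For every $C_0$ there are $\varepsilon>0$ and $L$ such that the following holds. Take at most $C_0$ distinct pairs $(i,Q)$, where $i\in[d]$ and $Q$ is a polynomial in $y=(y_1,\dots,y_l)$. Let each $y_a$ run over a progression in $W\Z$ with at least $\sqrt M$ terms, whose difference has no prime factor above $w$. Suppose that $Q(y)=O(N)$ for each $Q$. Then
\[
\E_y|\fS(y)-1|=o(1),\qquad\text{where}\quad\fS(y)=\E_{z\in X^d}\prod_{(i,Q)}\nu_i(z_i+Q(y)).
\]
\end{proposition}

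\begin{proof}
Take $\varepsilon=1/(10C_0+10)$. We use the correlation estimate of Tao and Ziegler \cite[Proposition 10.1]{TZ08}. For the divisor sum $\nu_i$ on $W\Z$, and at most $C_0$ shifts $h_j\in W\Z$, it says that the average of $\prod_j\nu_i(x+h_j)$ over an interval of length at least $\sqrt N$ is
\[
1+o(1)+O\Big(\exp\Big(O\Big(\sum\nolimits_p1/p\Big)\Big)-1\Big).
\]
Here the sum may be taken over the primes $w<p\le\exp(\log^2N)$ dividing some $h_j-h_{j'}$ with $j\ne j'$. Sorting by the largest prime gives
\[
\prod_p(1+C/p)-1\ll\sum_p\frac{\log^Cp}p
\]
for any set of primes. Split $X$ into $O(1)$ intervals at the points where a shift wraps around. Intervals shorter than $\sqrt N$ are negligible, as $\nu_i\ll N^{2\varepsilon}\log N$. Multiplying over $i$, we get
\begin{equation}\label{eq:pointwise}
|\fS(y)-1|\ll o(1)+\sum_\Delta\ \sum_{\substack{w<p\le\exp(\log^2N)\\ p\mid\Delta(y)}}\frac{\log^Cp}p,
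\end{equation}
where $C=C(C_0)$, and $\Delta$ runs over $O(1)$ expressions $Q-Q'+jN'$ with $Q\ne Q'$. Each $\Delta$ is nonconstant modulo $p$, so $p\mid\Delta(y)$ with probability $O(1/p+M^{-1/2})$. The average of \eqref{eq:pointwise} is therefore $o(1)+O(M^{-1/2}\log^{2C+2}N)$. Take $L=8C+9$.
\end{proof}

We use this proposition with one value of $C_0$, which depends only on $P_1,\dots,P_k$ and is specified in Section~\ref{sec:C0}.

\subsection{Systems}
A variable of \emph{level} $\lambda$ and \emph{degree} $e\le D$ runs over $q_\lambda[M^e/q_\lambda^2]$. At level $0$ we also allow a fixed dilate of this range. The degree is $1$ unless stated otherwise.

A \emph{system} consists of finitely many such variables $y$ and a finite set of pairs $(i,Q)$, called \emph{weights}. Our polynomials will have degree at most $D$ when each variable is counted with its degree, so Proposition~\ref{prop:forms} applies. Put
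\[
\int F=\lim\,\E_{z\in X^d}\,\E_y\,F(z,y)\prod_{(i,Q)}\nu_i(z_i+Q(y)).
\]
By Loeb's construction (see \cite{ES}), this is integration on a probability space, and every element of its $L^\infty$ is represented by a bounded function $F$. We use conditional expectations on this space.

To \emph{double} a set $E$ of variables is to replace each $t\in E$ by two copies $t^0,t^1$, and each weight by the set of its copies. Thus a weight involving $j$ variables of $E$ gives $2^j$ weights. We define
\[
\Delta_EF=\prod_{\gamma\in\{0,1\}^E}F(t^\gamma),\qquad \|F\|_E=\Big|\int\Delta_EF\Big|^{1/2^{|E|}},
\]
where the integral is taken in the doubled system.

\begin{lemma}\label{lem:rules}
\begin{enumerate}
\item[(i)] The following substitutions, made in a bounded integrand and in the weights, preserve the integral. We may translate $z$ by a function of the variables. We may replace a variable $y$ of level $\lambda$ and degree $e$ by $y+\sigma$, if $\sigma$ omits $y$ and $z$, is a multiple of $q_{\lambda+1}$, and is $O(M^e/q_{\lambda+1})$.
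\item[(ii)] If $|g_t|\le1$ and $g_t$ omits $t$ for each $t\in E$, then $|\int F\prod_{t\in E}g_t|\le\|F\|_E$.
\item[(iii)] Suppose that a weight involves every variable of $E$, and that the integrand is a product of bounded functions, each of which omits a variable of $E$. Then the weight can be deleted without changing the integral.
\end{enumerate}
\end{lemma}

\begin{proof}
The first substitution in (i) is exact. The second changes a proportion $o(1)$ of the range of $y$. This is harmless by Proposition~\ref{prop:forms}, applied on a slightly longer range.

For (ii), take $t\in E$, and write the product of the weights as $U_0U_1$, where $U_1$ collects those involving $t$. If $|g|\le1$ omits $t$, then
\[
|\E\,U_0\,g\,\E_tU_1F|^2\le(\E\,U_0)\ \E\,U_0|\E_tU_1F|^2,
\]
and $\E\,U_0=1+o(1)$. Iterate this. The argument does not need $F$ to be bounded.

For (iii), apply (ii) to $F=\nu_i(z_i+Q)-1$ in the system without the weight $(i,Q)$. The copies of $(i,Q)$ are distinct from each other and from the copies of the other weights. Expanding $\Delta_EF$ and using Proposition~\ref{prop:forms} gives $\|F\|_E=0$.
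\end{proof}

By (iii), if we add variables to a system, together with weights that each involve an added variable, then bounded functions on the old system keep their integrals.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Take $\varepsilon$ and $L$ from Proposition~\ref{prop:forms}, and suppose that the theorem fails for some $\delta$. Then, along a sequence $N\to\infty$, there are $A$ and $M$ for which the number of pairs $(a,p)$ is $o(N^dM/(\log^\kappa N\log M))$. Let $w$ grow so slowly that this number is even
\begin{equation}\label{eq:few}
o\Big(W^{-d-2}\frac{N^dM}{\log^\kappa N\log M}\Big).
\end{equation}

Discard the points of $A$ outside $[\delta'N,(1-\delta')N]^d$. If $\delta'>0$ is small in terms of $\delta$ and $d$, at least half of $A$ remains. Choose $b=(b_1,\dots,b_d)$ to be the most popular residue class modulo $W$, and let $A'=\{z\in X^d:z+b\in A\}$. For $z\in A'$ we have $\nu_i(z_i)=\chi(0)^2\frac{\phi(W)}W\varepsilon\log N$. The prime number theorem gives
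\[
\sigma:=\lim\E_{z\in X^d}1_{A'}(z)\prod_{i=1}^d\nu_i(z_i)>0.
\]
Define
\[
\calN(r)=\E_{z\in X^d}\prod_{j=1}^k1_{A'}(z+P_j(r))\prod_{i=1}^d\prod_{Q\in\mathcal Q_i}\nu_i(z_i+Q(r)).
\]
We need two propositions. The first is our transference principle, and the second is a form of the comparison method.

\begin{proposition}\label{prop:model}
For every fixed $K$ there is a random subset $Y$ of $\Omega_K$ with the following properties. Each point lies in $Y$ with probability $\sigma$. Each copy $\{\omega(y)+P_j(ny):j\in[k]\}$ is contained in $Y$ with probability $\lim\E_{r\in W[M/W^2]}\calN(nr)$.
\end{proposition}

\begin{proposition}\label{prop:comparison}
For every fixed $n\ge1$ and either sign,
\[
\E_{r\in W[nM/W^2]}\Big(\frac{\phi(W)}W\Lambda'(r\pm1)-1\Big)\calN(r)=o(1).
\]
\end{proposition}

Take $K$ from Theorem~\ref{thm:BL} for the density $\sigma$. With positive probability $Y$ has density at least $\sigma$, and so contains a copy. There are finitely many copies, so $\lim\E_{r\in W[M/W^2]}\calN(nr)>0$ for some $n$. Since $\calN\ge0$, we may extend this average to all of $W[nM/W^2]$. Proposition~\ref{prop:comparison} then gives
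\[
\lim\E_{r\in W[nM/W^2]}\frac{\phi(W)}W\Lambda'(r+1)\calN(r)>0.
\]
Here $r+1\le M$. Also $P_j(r)=o(N)$, so configurations in $A'$ do not wrap around $X^d$. Each pair $(z,r)$ that contributes has weight $O(\log^\kappa N\log M)$. The number of pairs $(a,p)$ is therefore
\[
\gg\frac{(N/W)^d\,(M/W^2)}{\log^\kappa N\log M}
\]
along a subsequence, which contradicts \eqref{eq:few}. For the step $p+1$, use $\Lambda'(r-1)$. \qed

\section{PET induction and proof of Proposition \ref{prop:comparison}}\label{sec:pet}

\subsection{Removing terms and weights}
Declare some variables $\rho=(\rho_1,\dots,\rho_l)$ of degree one to be \emph{active}, and the others, $\zeta$, to be \emph{passive}. A \emph{term at} $R\in\Z[\rho,\zeta]^d$ is a function $g(z+R,\zeta)$ with $g$ bounded. Terms at the same position can be merged.

Consider $\int G\prod_\alpha g_\alpha$, where $g_\alpha$ is a term at $R_\alpha$ with $|g_\alpha|\le1$, and $G$ is a further factor. Let $S$ be one of the $R_\alpha$, and let $h$ be a new $l$-tuple of variables, of higher level than those of $\rho$. Substitute $z-S$ for $z$, and then $\rho+h$ for $\rho$. The terms for which $R_\alpha-S$ omits $\rho$ now omit $h$. Remove them by Lemma~\ref{lem:rules}(ii), doubling the tuple $h$ as a single variable, and undo the substitutions. We obtain
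\begin{equation}\label{eq:step}
\Big|\int G\prod_\alpha g_\alpha\Big|^2\le\int GG^*\prod_{\alpha\text{ not removed}}g_\alpha g_\alpha^*,
\end{equation}
where
\[
F^*(z,\rho)=F\big(z+S(\rho)-S(\rho+h'-h),\ \rho+h'-h\big).
\]
We call this a \emph{step at} $S$. The new variables $h,h'$ are passive.

A term at $R$ gives terms at its \emph{descendants} $R$ and
\[
R^*=R+(R-S)(\rho+h'-h)-(R-S)(\rho).
\]
In the same way a weight $(i,Q)$ is joined by $(i,Q^*)$, and $Q^*\ne Q$ exactly when $Q-S_i$ involves $\rho$. Setting $h=h'$ turns $R^*$ into $R$. Hence distinct polynomials have distinct descendants. Also, if the difference of two polynomials involves $\rho$, then so do the differences between the descendants of one and those of the other.

\begin{lemma}\label{lem:elim}
Some finite sequence of steps removes all the terms.
\end{lemma}

\begin{proof}
Let $e$ be the largest degree in $\rho$ of a difference of two positions. If no difference involves $\rho$, one step suffices. Otherwise put two positions in the same \emph{class} when their difference has degree less than $e$. We induct on $e$, and then on the number of classes. By induction, the terms in one class can be removed by steps at their own positions and descendants. Apply these steps to all the terms. Since $R^*-R$ always has degree less than $e$, no new class appears, and one class disappears.
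\end{proof}

\begin{lemma}\label{lem:delete}
Suppose that the integrand is a product of terms at positions $R_\alpha$. Let $(i,Q)$ be a weight such that $Q-R_{\alpha,i}$ involves $\rho$ for every $\alpha$. Then this weight can be deleted.
\end{lemma}

\begin{proof}
Work in the system without the weight, and put $G=\nu_i(z_i+Q)-1$. The substitutions in \eqref{eq:step} remain valid, by linearity. Remove all the terms, in $s$ steps say. At each step $Q'-S_i$ involves $\rho$ for every descendant $Q'$ of $Q$. So we end with $\int\prod_{Q'}(\nu_i(z_i+Q')-1)$, taken over $2^s$ distinct polynomials, none of which is a weight in coordinate $i$. This vanishes by Proposition~\ref{prop:forms}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:comparison}}
Let $U=W[nM/W^2]$ and $\theta(r)=(\frac{\phi(W)}W\Lambda'(r\pm1)-1)1_U(r)$. Apply Lemma~\ref{lem:elim} with $\rho=r$ and $G=\theta$, with one change: $h$ and $h'$ run over $U$, and $r$ runs over $W\Z\cap[-\max U,\max U]$. The integrand always contains the factor $\theta(r)$, so the substitutions are exact. After $s$ steps, it remains to prove that
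\[
\E_{r,h,h'}\,\Theta\,\fS=o(1),\qquad\text{where}\quad\Theta=\prod_{\gamma\in\{0,1\}^s}\theta\big(r+\gamma\cdot(h'-h)\big),
\]
and $\fS=\fS(r,h,h')$ is as in Proposition~\ref{prop:forms}.

We use the theorem of Green, Tao and Ziegler on linear equations in primes (\cite[Theorem 5.1]{GT10}, with \cite{GT12,GTZ}). Take pairwise linearly independent linear forms $\ell$, and a convex set in $[-H,H]^l$ on which they are positive. If $H\to\infty$ and $w$ grows slowly enough, the theorem says that $\prod_\ell\frac{\phi(W)}W\Lambda'(W\ell\pm1)-1$ has sum $o(H^l)$ over the lattice points of this set. Expanding $\Theta$ gives $\E\,\Theta=o(1)$ and $\E|\Theta|=O(1)$.

It remains to show that $\E|\Theta||\fS-1|=o(1)$. By \eqref{eq:pointwise} and the choice of $L$, it is enough to prove that
\begin{equation}\label{eq:primeweight}
\E\,|\Theta|\,1_{p\mid\Delta}\ll p^{-1/2}+M^{-1/4}\qquad(p>w).
\end{equation}
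If $p>(\log M)^{2^{s+1}}$, this follows from the bound $|\Theta|\ll(\log M)^{2^s}$. For smaller $p$, the upper bound sieve \cite[Theorem 2.2]{HR} gives
\[
\E_r|\Theta|\,1_{r\equiv a\ (\mathrm{mod}\ p)}\ll\mathfrak s(h,h')/p.
\]
If the numbers $\gamma\cdot(h'-h)$ are distinct, $\mathfrak s$ is a product $\prod(1+O(1/p'))$ over the primes $p'>w$ dividing one of their differences. Otherwise we take $\mathfrak s=(\log M)^{2^s}$. The calculation in the proof of Proposition~\ref{prop:forms} shows that $\E\,\mathfrak s^2\ll1$. The polynomial $\Delta(\cdot,h,h')$ has $O(1)$ roots modulo $p$, except for a proportion $O(1/p)$ of the pairs $(h,h')$. The Cauchy--Schwarz inequality in $(h,h')$ now gives \eqref{eq:primeweight}. \qed

\section{Box norms with weights}\label{sec:box}

\subsection{An inverse theorem}
We need an inverse theorem for $\|\cdot\|_E$ in which the correlating functions retain the form of $F$.

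Fix $I\subseteq[d]$, and consider systems whose weights all have $i\in I$. Suppose that we are given a variable $r$ and a family $\mathcal B$ of sets of other variables. Neither $r$ nor a variable in one of these sets may occur in a weight or in a set $E$ below. Suppose also that we are given a finite set $J$ of polynomial maps in $r$ whose coordinates in $I$ vanish.

A \emph{factor} is a function $g(z+\omega(r),\zeta)$, where $\omega\in J$, the tuple $\zeta$ consists of the variables other than $r$, and $g$ is bounded and omits all the variables of some $B\in\mathcal B$. A \emph{monomial} is a product of factors. We say that it omits $t$ if each of its factors does. Let $\calF$ be the $\sigma$-algebra generated by the factors. Let $\calK_E$ be the one generated by the factors that omit some variable of $E$. In the \emph{plain case} there is no $r$, $J=\{0\}$ and $\mathcal B=\{\emptyset\}$, so that every bounded function is a monomial.

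Every element of $L^\infty(\calF)$ is an $L^2$ limit of uniformly bounded linear combinations of monomials. So if monomials have the same integrals in two systems, we can identify their spaces $L^\infty(\calF)$. Multilinear identities and inequalities extend to these spaces by continuity.

\begin{lemma}\label{lem:dens}
Let $\Sigma'$ be obtained from a system $\Sigma$ by adding variables $\xi$, together with weights that each involve an added variable. Let $E$ be a set of variables of $\Sigma$, and let $F\in L^\infty(\calF)$ be defined on $\Sigma$. Suppose that
\[
\int_{\Sigma'}F\prod_{t\in E}g_t\ne0
\]
for some monomials $g_t$ on $\Sigma'$ omitting $t$. Then the same holds on $\Sigma$, for some monomials on $\Sigma$.
\end{lemma}

\begin{proof}
We induct on $|E|$, and then on the number of added weights that involve a variable of $E$. The case $E=\emptyset$ follows from Lemma~\ref{lem:rules}(iii). Represent $F$ by a bounded function.

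Suppose first that no added weight involves a variable of $E$. We may assume that the integral is positive. Let $x$ consist of the $z_i$ with $i\in I$, and of the variables of $\Sigma$ other than $r$, those in $E$, and those in the sets $B$. The product $U$ of the added weights is a function of $(x,\xi)$. Let $\Psi(x,\xi)$ be the average, over the remaining coordinates, of $F\prod g_t$ times the weights of $\Sigma$. Choose $\xi(x)$ to maximize $\Psi(x,\cdot)$. Lemma~\ref{lem:rules}(iii), applied to the sign of $\E_\xi U-1$, gives $\int_\Sigma|\E_\xi U-1|=0$. Therefore
\[
0<\lim\E_{x,\xi}U\Psi\le\lim\E_x\Psi(x,\xi(x)).
\]
The maps in $J$ do not move $x$. So substituting $\xi(x)$ for $\xi$ in $g_t$ gives a monomial on $\Sigma$ that omits $t$, as required.

Now let an added weight $\nu^*$ involve exactly the variables of a nonempty set $E'\subseteq E$, among those of $E$. Put $E''=E\setminus E'$ and $H=F\prod_{t\in E'}g_t$. By Lemma~\ref{lem:rules}(ii), $\int\Delta_{E''}H\ne0$, and $\nu^*$ has not been doubled. Each copy of $F$ omits the added variables, one of which occurs in $\nu^*$. Each copy of $g_t$ omits $t\in E'$. So $\nu^*$ can be deleted by Lemma~\ref{lem:rules}(iii).

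Let $\Sigma''$ be $\Sigma'$ without $\nu^*$. In the doubling of $\Sigma''$, approximate all copies of $H$ except $H(t^0)$ by combinations of monomials. Each of these copies omits some $t^0$ with $t\in E''$. The induction hypothesis for $E''$, with $\Sigma''$ in the role of $\Sigma$, gives monomials $g'_t$ on $\Sigma''$, omitting $t$, with
\[
\int_{\Sigma''}F\prod_{t\in E'}g_t\prod_{t\in E''}g'_t\ne0.
\]
There is now one added weight fewer, and the inner induction applies.
\end{proof}

\begin{corollary}\label{cor:inverse}
Let $E\ne\emptyset$ and $F\in L^\infty(\calF)$. Then $\|F\|_E=0$ if and only if $\E(F\mid\calK_E)=0$.
\end{corollary}

\begin{proof}
One direction is Lemma~\ref{lem:rules}(ii). If $\int\Delta_EF\ne0$, approximate all copies of $F$ except $F(t^0)$ by combinations of monomials, and apply Lemma~\ref{lem:dens}.
\end{proof}

\begin{corollary}\label{cor:commute}
For $U\subseteq E$, let $\mathcal A_U$ be the $\sigma$-algebra generated by all bounded functions that omit the variables in $E\setminus U$. For a nonempty family $\mathfrak a$ of subsets of $E$, closed under taking subsets, let $\Pi_{\mathfrak a}$ be the conditional expectation on $\bigvee_{U\in\mathfrak a}\mathcal A_U$. Then $\Pi_{\mathfrak b}\Pi_{\mathfrak a}=\Pi_{\mathfrak a\cap\mathfrak b}$.
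\end{corollary}

\begin{proof}
We show, by induction on $|\mathfrak a\setminus\mathfrak b|$, that $\Pi_{\mathfrak b}$ maps the range of $\Pi_{\mathfrak a}$ into that of $\Pi_{\mathfrak a\cap\mathfrak b}$. This is clear if $\mathfrak a\subseteq\mathfrak b$. Otherwise let $U$ be maximal in $\mathfrak a\setminus\mathfrak b$. By the plain case of Lemma~\ref{lem:dens}, a function in $L^\infty(\mathcal A_U)$ that is orthogonal to $\bigvee_{U'\subsetneq U}\mathcal A_{U'}$ is orthogonal to $\bigvee_{U'\not\supseteq U}\mathcal A_{U'}$. No other member of $\mathfrak a\cup\mathfrak b$ contains $U$. Consider a product $\prod_{U'\in\mathfrak a}F_{U'}$ with $F_{U'}\in L^\infty(\mathcal A_{U'})$. Replacing $F_U$ by its conditional expectation on $\bigvee_{U'\subsetneq U}\mathcal A_{U'}$ does not change the image of this product under $\Pi_{\mathfrak b}$. This reduces us to $\mathfrak a\setminus\{U\}$.
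\end{proof}

\subsection{Lifts}
A \emph{direction} is a nonzero vector in $\Z^d$, together with a level and a degree. Let $\bv=(v_1,\dots,v_s)$ be a list of directions. To \emph{lift} a system along $\bv$, we add variables $t_1,\dots,t_s$ with these levels and degrees, and replace $z$ by $z+t\cdot\bv$ in the weights, where $t\cdot\bv=\sum t_cv_c$. Put
\[
F^{\bv}(z,y,t)=F(z+t\cdot\bv,y),\qquad\|F\|_{\bv}=\|F^{\bv}\|_{\{t_1,\dots,t_s\}}.
\]
Lifting preserves integrals. By Lemma~\ref{lem:rules}(ii), lengthening $\bv$ can only increase $\|F\|_{\bv}$. Repeating a direction if necessary, we always take $s\ge2$.

\begin{lemma}\label{lem:decomp}
Let $E_0$ be a set of variables of the system, possibly empty, and put $E=E_0\cup\{t_1,\dots,t_s\}$. For every $F\in L^\infty(\calF)$ there is $\widetilde F\in L^\infty(\calF)$ with
\[
\widetilde F^{\bv}=\E(F^{\bv}\mid\calK_E)\qquad\text{and}\qquad\|(F-\widetilde F)^{\bv}\|_E=0.
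\]
\end{lemma}

\begin{proof}
The adjoint of lifting is $\mathsf A\Phi(z,y)=\E_t\Phi(z-t\cdot\bv,y,t)$. So $\Phi\mapsto(\mathsf A\Phi)^{\bv}$ is an orthogonal projection. Let $\Phi$ be a product of factors that each omit a variable of $E$. Then $\mathsf A\Phi$ is an average of monomials. Also $(\mathsf A\Phi)^{\bv}$ is a bounded multiple of an average, over $n$, of the functions
\[
\Phi(z-n\cdot\bv,y,t+n)\prod_{c=1}^s1(t_c+n_c\text{ lies in the range of }t_c).
\]
Since $s\ge2$, these are products of the same kind as $\Phi$. By random sampling, an average of uniformly bounded functions is within $O(l^{-1/2})$ in $L^2$ of the average of some $l$ of them. Hence $\mathsf A$ maps $L^2(\calK_E)$ into $L^2(\calF)$, and the projection preserves $L^2(\calK_E)$. Being self-adjoint, the projection commutes with $\E(\cdot\mid\calK_E)$. So $\widetilde F=\mathsf A\,\E(F^{\bv}\mid\calK_E)$ has the first property. The second follows from Corollary~\ref{cor:inverse}.
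\end{proof}

\section{Control by transversal directions}\label{sec:control}
Fix a nonempty set $I\subseteq[d]$. The \emph{$I$-part} of a vector is the tuple of its coordinates in $I$. A direction is \emph{transversal} if its $I$-part is nonzero.

\subsection{A toy example}
Take $d=2$ and $I=\{1\}$, and consider an average of $f_1(z)f_2(z+(y,y^2))$. The PET induction leads to the direction $v=(0,1)$, which is not transversal. It does so, however, at a scale close to $M^2$. Suppose that the lift of $f_2$ along $(v,v)$ is $g_1(z,t_2)g_2(z,t_1)$. When $y$ is close to $y_1$, we can let $t_2$ carry the quadratic part of the shift:
\[
f_2\big(z+(y,y^2)+(t_1+t_2)v\big)=g_1\big(z+(y,y_1^2),\,t_2+y^2-y_1^2\big)\,g_2\big(z+(y,y_1^2),\,t_1\big).
\]
Doubling $t_1$ removes $g_1$. For fixed $y_1$, what remains is an average along the linear map $(y,0)$, whose direction is transversal. One copy of $v$ has been traded for transversal directions, and we can repeat the argument.

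\subsection{Patterns}
A \emph{pattern} is a set of $m\ge2$ polynomial maps $R_j(u,y)$, of degree at most $D$, with $R_j(u,0)=0$. Here $y=(y_1,\dots,y_l)$, and the variable $u$ may be absent. A \emph{setting of level $\lambda$} consists of:
\begin{itemize}
\item active variables $\rho=(\rho_1,\dots,\rho_l)$, of levels at most $\lambda$;
\item passive variables $\zeta$, including $u$, which has degree one;
\item an $l$-tuple $y^{(0)}$ of sums, possibly empty, of passive variables of degree one;
\item a finite nonempty set $\calL_i$ of linear forms in $\zeta$, for each $i\in I$.
\end{itemize}
We evaluate the pattern at $(u,y^{(0)}+\rho)$. The weights \emph{attached} to a position $R$ are $(i,R_i+\ell)$ for $i\in I$ and $\ell\in\calL_i$. The \emph{count} of bounded functions $f_j(z,\zeta)$ is $\int\prod_jf_j(z+R_j,\zeta)$, with the weights attached to the $R_j$. Norms of $f_j$ are taken in the system with variables $\zeta$ and the weights attached to $0$. By Lemma~\ref{lem:delete}, the count is continuous in each $f_j$ for the $L^1$ norm of that system.

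A list $\bv$ \emph{controls} the pattern at level $\lambda$ if, in every setting of level $\lambda$, the count vanishes whenever some $\|f_j\|_{\bv}=0$. Subtracting one $R_j$ from all of them does not change the counts.

We shall use the following observation three times. Start with a count, and perform some steps, or the substitution in the first part of the proof of Proposition~\ref{prop:conc}. Then
\begin{equation}\label{eq:attached}
\text{every weight not attached to a remaining term can be deleted.}
\end{equation}
Indeed, each weight has the form $(i,Q+\ell)$ with $\ell\in\calL_i$. Let $R$ be the position of a term. Setting the new variables to zero turns $Q-R_i$ into some $R_{j,i}-R_{j',i}$, which is zero or involves $\rho$. So $Q-R_i$ is zero, or involves $\rho$ or a new variable. Now apply Lemma~\ref{lem:delete} with all these variables active.

Call a pattern \emph{simple} if
\[
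\partial_u\partial_{y_a}R_j=\pm\partial_{y_a}^2R_j\qquad\text{for all }j\text{ and }a,
\]
with a sign depending only on $a$. Let $\Gamma_e\subseteq\Z^d$ be the group generated by the coefficients of the $R_j$ at the monomials of total degree $e$.

\subsection{Control by fixed directions}

\begin{proposition}\label{prop:conc}
At each level $\lambda$, a simple pattern is controlled by a list of directions of level $\lambda+3$, in which each direction of degree $e$ is a primitive element of $\Gamma_e$.
\end{proposition}

We need a lemma, which is a variant of the approximate symmetry theorem in \cite[Section 2]{TZ18}.

\begin{lemma}\label{lem:fill}
Let $V(h)$ be a polynomial map, possibly with a constant term. Let $jv$, with $j\ne0$, be its coefficient at a monomial of degree $e-1$. There is $m_0=m_0(V)$ with the following property. Let $h^{(1)},\dots,h^{(m_0)}$ be tuples of variables of level $\lambda+1$, and let $n$ be a variable of level $\lambda+3$ and degree $e$. Then, with probability $1-o(1)$, there are multiples $\tau_a$ of $q_{\lambda+2}$ such that
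\[
|\tau_a|\le M/q_{\lambda+2}\qquad\text{and}\qquad\sum_{a\le m_0}\tau_aV(h^{(a)})=nv.
\]
\end{lemma}

\begin{proof}
Let $h^\beta$ run over the monomials of $V$, and let $h^{\beta_0}$ be the given one. Divide the $h^{(a)}$ by $q_{\lambda+1}$ and the $\tau_a$ by $q_{\lambda+2}$. Put
\[
H=M/q_{\lambda+1}^2,\qquad T=M/q_{\lambda+2}^2,\qquad n'=n/(jq_{\lambda+2}q_{\lambda+1}^{e-1}).
\]
Then $n'=o(TH^{e-1})$, and $n'$ is eventually divisible by any fixed integer, uniformly in $n$.

Let $m_h$ be the law of the vector $(\sum_a\tau_a(h^{(a)})^\beta)_\beta$ for independent uniform $\tau_a\in[T]$. Let $m_h'$ be its translate by $n'$ in the coordinate $\beta_0$. If their supports meet, subtracting two representations proves the claim. Each support has $O(Z)$ points, where $Z=\prod_\beta TH^{|\beta|}$. So if the supports are disjoint, then $\|m_h-m_h'\|_2^2\gg1/Z$. By Parseval's identity,
\[
\E_h\|m_h-m_h'\|_2^2=\int\varphi(\xi)^{m_0}|1-\e(n'\xi_{\beta_0})|^2\,d\xi,\qquad\varphi(\xi)=\E_{h,\tau,\tau'}\,\e\Big((\tau-\tau')\sum_\beta\xi_\beta h^\beta\Big).
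\]
Here $0\le\varphi\le1$. Weyl's inequality, in the form of \cite[Lemma 2.1]{TZ18}, says the following. If $\varphi(\xi)\ge\eta$, then either $T\ll\eta^{-O(1)}$, or there is a positive integer $q\ll\eta^{-O(1)}$ with
\[
\|q\xi_\beta\|_{\mathbb R/\Z}\ll\eta^{-O(1)}/(TH^{|\beta|})\qquad\text{for all }\beta.
\]
As $Z\le T^{O(1)}$, the set $\{\varphi\ge\eta\}$ has measure $O(\eta^{-C}/Z)$ in both cases, where $C=C(V)$. For fixed $\eta$ we have $\e(n'\xi_{\beta_0})=1+o(1)$ on this set. If $m_0\ge C+1$, a dyadic decomposition shows that its complement contributes $O(\eta/Z)$. The integral is therefore $o(1/Z)$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conc}]
Since lists can be joined, it is enough to treat $f_1$. We may assume that $R_1=0$, that $|f_j|\le1$, and that the count is nonzero.

\emph{Polynomial directions.} Suppose that the largest degree in $\rho$ of a position is $e\ge2$. As in Lemma~\ref{lem:elim}, remove a class that does not contain $0$, using new variables of level $\lambda+1$. Each $S$ used has degree $e$, so $0^*$ has degree $e-1\ge1$. Thus $f_1$ remains the only term whose position omits $\rho$. Repeating this, we reach a nonzero integral of $f_1(z,\zeta)$ times terms at positions $S_1,\dots,S_s$ of degree exactly one in $\rho$. Let $h$ denote all the new variables.

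For each $\alpha\in[s]$ choose $a(\alpha)$ with $V_\alpha:=-\partial_{\rho_{a(\alpha)}}S_\alpha\ne0$. The map $S_\alpha$ is an integer combination of the $R_j$, with $y$ translated by linear forms in $h$. So it satisfies the identities that define simplicity. Its second derivatives in $y$ vanish, and hence $V_\alpha$ depends only on $h$. The coefficient of $h^\beta$ in $V_\alpha$ lies in $\Gamma_{|\beta|+1}$.

Take variables $t_\alpha$ of level $\lambda+1$. Add $t_\alpha$ to $\rho_{a(\alpha)}$ for each $\alpha$, and add $\sum t_\alpha V_\alpha(h)$ to $z$. The term at $S_\alpha$ now omits $t_\alpha$. Apply Lemma~\ref{lem:rules}(ii), then \eqref{eq:attached}, and then Corollary~\ref{cor:inverse}. We find that
\[
f_1\Big(z+\sum\nolimits_\alpha t_\alpha V_\alpha(h),\zeta\Big),
\]
with only its own attached weights, has nonzero correlation with a product of bounded functions, each of which omits some $t_\alpha$.

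\emph{Many blocks.} Let $m_1=s\max_\alpha m_0(V_\alpha)$. Take a large fixed number $m_2$ of blocks $(h^{(a)},t^{(a)})$ of such variables, and put
\[
F=f_1\Big(z+\sum_{a\le m_2}\sum_\alpha t^{(a)}_\alpha V_\alpha(h^{(a)}),\zeta\Big),
\]
with its attached weights. Let $\Pi_a$ be the conditional expectation on the $\sigma$-algebra generated by the functions that omit some $t_\alpha^{(a)}$. Absorbing the other blocks into $z$, we see that $\|\Pi_aF\|_2^2\ge c_1$, with $c_1>0$ independent of $a$ and $m_2$.

The $\Pi_a$ commute, by Corollary~\ref{cor:commute} applied to two blocks at a time. If every product of $m_1$ distinct $\Pi_a$ annihilated $F$, then decomposing $F$ into joint eigenfunctions would give $m_2c_1\le m_1\|F\|_2^2$. This is false for large $m_2$. We may therefore assume that $\Pi_1\cdots\Pi_{m_1}F\ne0$. By Corollary~\ref{cor:commute} again,
\[
\int F\prod_{\mathbf c\in[s]^{m_1}}g_{\mathbf c}\ne0
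\]
for some bounded functions $g_{\mathbf c}$, where $g_{\mathbf c}$ omits $t^{(a)}_{c_a}$ for every $a\le m_1$.

\emph{Fixed directions.} In each $\mathbf c$, some index $\alpha$ occurs at least $m_0(V_\alpha)$ times. Choose a nonzero coefficient of $V_\alpha$, at a monomial of degree $e-1$ say. It is a multiple of a primitive element $v_{\mathbf c}$ of $\Gamma_e$. Introduce a variable $n_{\mathbf c}$ of level $\lambda+3$ and degree $e$.

Lemma~\ref{lem:fill} gives shifts of the variables omitted by $g_{\mathbf c}$, depending only on $n_{\mathbf c}$ and the $h^{(a)}$, which move the argument of $f_1$ by $n_{\mathbf c}v_{\mathbf c}$. Take these shifts to be zero on the exceptional set, which is negligible by Proposition~\ref{prop:forms}. Make all the shifts at once, using Lemma~\ref{lem:rules}(i). The argument of $f_1$ and its weights are translated by $\sum n_{\mathbf c}v_{\mathbf c}$, while $g_{\mathbf c}$ omits $n_{\mathbf c}$. Apply Lemma~\ref{lem:rules}(ii) and absorb the blocks into $z$. We get $\|f_1\|_{\bv}\ne0$ for the list $\bv=(v_{\mathbf c})$, which depends only on the pattern and on $\lambda$.
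\end{proof}

\subsection{The general case}
We first carry out the argument of the toy example when no two points have the same $I$-part.

\begin{proposition}\label{prop:single}
Suppose that the members of a simple pattern have distinct $I$-parts. Then, at each level $\lambda$, the pattern is controlled by a list of transversal directions.
\end{proposition}

\begin{proof}
We induct on $\sum_e\operatorname{rank}\Gamma_e$, and start with the list from Proposition~\ref{prop:conc}. Suppose that $\bv=(v_1,\dots,v_s)$ controls the pattern, and that $v_s$ is one of the original directions and is not transversal. Let $e$ be its degree. Write $\Gamma_e=\Z v_s\oplus\Gamma'$, and decompose the parts of degree $e$ accordingly:
\[
R_j=R_j'+T_jv_s,
\]
where $T_j$ is homogeneous of degree $e$. The $R_j'$ form a simple pattern with the same $I$-parts and smaller total rank. By induction, a transversal list $\bv'$ controls it at level $\lambda+4$. We claim that $\bv''=(v_1,\dots,v_{s-1},\bv')$ controls the original pattern. Applying this to each nontransversal direction in turn proves the proposition.

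We may assume that $\|f_1\|_{\bv''}=0$ and $R_1=0$, so that $R_1'=0$ and $T_1=0$. By the plain case of Lemma~\ref{lem:decomp}, and since $\bv$ controls the pattern, we may assume that $f_j^{\bv}$ is $\calK_{\{t_1,\dots,t_s\}}$-measurable for $j\ge2$.

Substitute $\rho+\rho'$ for $\rho$, where $\rho'$ has level $\lambda+4$, and lift along $\bv$. From now on only $\rho'$ is active. Put $y^{(1)}=y^{(0)}+\rho$ and
\[
\sigma_j=T_j(u,y^{(1)}+\rho')-T_j(u,y^{(1)}).
\]
This is a multiple of $q_{\lambda+4}$ of size $O(M^e/q_{\lambda+4})$. The $j$-th term equals
\begin{equation}\label{eq:relift}
f_j^{\bv}\big(z+R_j'(u,y^{(1)}+\rho')+T_j(u,y^{(1)})v_s,\ \zeta,\ t_1,\dots,t_{s-1},\ t_s+\sigma_j\big).
\end{equation}
No weight involves $t_s$. By Lemmas~\ref{lem:rules}(i) and~\ref{lem:delete}, a bounded function substituted for $f_j^{\bv}$ in \eqref{eq:relift} keeps its $L^1$ norm. By approximation, it is enough to show that the integral vanishes when, for $j\ge2$, we replace $f_j^{\bv}$ by a product $\prod_cg_{j,c}$ in which $g_{j,c}$ omits $t_c$.

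Apply Lemma~\ref{lem:rules}(ii) with $E=\{t_1,\dots,t_{s-1}\}$. This removes the $g_{j,c}$ with $c<s$. Since $g_{j,s}$ omits $t_s$, it does not see $\sigma_j$, and so it is a term at $R_j'$. We are left with a count for the pattern $(R_j')$ in a setting of level $\lambda+4$. The new set $\calL_i$ consists of the forms $\ell+\sum_{c<s}t_c^{\gamma_c}v_{c,i}$. The first function is $\Delta_Ef_1^{\bv}$, and
\[
\|\Delta_Ef_1^{\bv}\|_{\bv'}=\|f_1\|_{\bv''}^{2^{s-1}}=0.
\]
So this count vanishes.
\end{proof}

We now return to the configuration $P_1,\dots,P_k$, regarded as a pattern in one variable. Divide it into groups $J_1,\dots,J_m$ according to the $I$-part. Take a setting with one active variable $r$, of level $0$, and with $y^{(0)}=0$. Let $\calF_a$ be the $\sigma$-algebra generated by the terms at the members of $J_a$. By Lemma~\ref{lem:delete}, the measure on $\calF_a$ does not change if we keep only the weights attached to $J_a$. Norms of functions in $L^\infty(\calF_a)$ are taken in this smaller system.

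\begin{proposition}\label{prop:flats}
Suppose that $m\ge2$. There is a transversal list $\bv_I$, depending only on $P_1,\dots,P_k$ and $I$, with the following property. In every such setting, if $F_a\in L^\infty(\calF_a)$ for $a\in[m]$ and some $\|F_a\|_{\bv_I}=0$, then $\int F_1\cdots F_m=0$.
\end{proposition}

\begin{proof}
It is enough to find a list for $F_1$. We may assume that $0\in J_1$, that $F_2\cdots F_m$ is a product of terms, and that the integral is nonzero.

Remove these terms by Lemma~\ref{lem:elim}, with $G=F_1$ and new variables $h,h'$ of level $1$. Then delete weights by \eqref{eq:attached}. We obtain
\begin{equation}\label{eq:cube}
\int\prod_\gamma F_1\big(z+S_\gamma,\ r+\gamma\cdot(h'-h),\ \zeta\big)\ne0,
\end{equation}
where the $S_\gamma$ are the descendants of $S_0=0$, and the weights are those attached to them. These operations are first made for combinations of products of terms. They extend to $F_1$ by continuity, because each copy has the same distribution as $F_1$, by Lemmas~\ref{lem:delete} and~\ref{lem:rules}(i). At each step, the $I$-part of $S_\gamma-S$ involves $r$. Hence the $S_\gamma$ have distinct $I$-parts.

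Approximating the copies with $\gamma\ne0$, we may replace them in \eqref{eq:cube} by a product of terms, at positions
\[
S_\gamma+P_j(r+\gamma\cdot(h'-h))\qquad(\gamma\ne0,\ P_j\in J_1).
\]
Now regard $r$ as the passive variable $u$, and $(h,h')$ as active. Absorb $P_j(u)$ into the corresponding function. The positions then vanish when $h=h'=0$, and their $I$-parts are nonzero. Every weight not attached to $0$ involves $h$ or $h'$. So by Lemma~\ref{lem:rules}(iii), we may replace the remaining copy of $F_1$ by any bounded function $f(z,\zeta,u)$ that represents it in its own system. This $f$ is a single term at $0$.

Apply Lemma~\ref{lem:elim} a second time, with $G=f$ and new variables of level $2$, and use \eqref{eq:attached}. We obtain a nonzero count in which every function equals $f$. Its positions are descendants of $0$, and as before they have distinct $I$-parts. They form a pattern in $u$ and in all the variables $y_a$ introduced in the two rounds. This pattern depends only on $P_1,\dots,P_k$ and $I$.

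Each position is a sum of one-variable polynomial maps evaluated at forms $u+\sum_a\gamma_a\epsilon_ay_a$. Here $\gamma_a\in\{0,1\}$, and the sign $\epsilon_a$ depends only on $a$. Since $\gamma_a^2=\gamma_a$, such sums satisfy $\partial_u\partial_{y_a}=\epsilon_a\partial_{y_a}^2$. The pattern is therefore simple. Proposition~\ref{prop:single} gives a transversal list $\bv$ with $\|F_1\|_{\bv}=\|f\|_{\bv}\ne0$.
\end{proof}

\section{Proof of Proposition \ref{prop:model}}\label{sec:model}

\subsection{Labels and models}
For $I\subseteq[d]$, an \emph{$I$-flat} is a maximal subset of $\Omega_K$ whose members have the same $I$-part. For nonempty $I$, let $\bv_I$ be the list from Proposition~\ref{prop:flats}. If all the $P_j$ have the same $I$-part, let $\bv_I$ be any transversal list.

Order the subsets of $[d]$ so that larger sets come first. There is one \emph{stage} for each of them. The \emph{frame} at stage $I$ is the list $(v_c)$ obtained by joining the lists of the earlier stages. Let $t=(t_c)$ be its variables. The \emph{type} of a set $B$ of frame variables is
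\[
\{i\in[d]:v_{c,i}=0\text{ for all }t_c\in B\}.
\]
A \emph{label} is a $\{0,1\}$-valued function $g(z,t)$, together with a set $B$ of variables that it omits. Its type is the type of $B$. Lifting along $\bv_I$ turns a label into a label of the same type in the next frame.

For $S\subseteq\Omega_K$ and $I'\subseteq[d]$, let $\Sigma(S,I')$ be the system with variables $r\in W[M/W^2]$ and $t$, and with the weights
\[
\Big(i,\ \omega_i(r)+\sum\nolimits_ct_cv_{c,i}\Big)\qquad(i\in I',\ \omega\in S).
\]
Call $(S,I')$ \emph{admissible} if $S$ lies in an $I'$-flat, or if $S$ is a copy and $I'=[d]$. A \emph{model} for a finite set of labels is a family of $\{0,1\}$-valued random variables $Y_{g,\omega}$, indexed by these labels and by $\omega\in\Omega_K$, with the following property. For each admissible $(S,I')$, the variables $Y_{g,\omega}$ with $\omega\in S$ and $\operatorname{type}(g)\subseteq I'$ have the same joint law as the functions $g(z+\omega(r),t)$ on $\Sigma(S,I')$.

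We prove the following by backward induction on the stage.

\begin{lemma}\label{lem:model}
At stage $I$, every finite set of labels whose types do not precede $I$ has a model.
\end{lemma}

At the first stage the frame is empty, and a model for the single label $1_{A'}$ gives Proposition~\ref{prop:model}.

At the last stage all labels have empty type. Take the joint law of all the functions $g(z+\omega(r),t)$ with no weights. For each $i$, every label omits a variable $t_c$ with $v_{c,i}\ne0$. So all the weights of $\Sigma(S,I')$ can be deleted by Lemma~\ref{lem:rules}(iii), and this law is a model.

\subsection{The inductive step}
Let $I\ne\emptyset$, and let a finite set of labels be given. If none has type $I$, we just lift them to the next frame. Otherwise put $\bv=\bv_I$. Let $E_0$ be the set of current frame variables with transversal directions, and let $E$ consist of $E_0$ and the variables of $\bv$. Every given label whose type is not $I$ omits a variable of $E_0$, because its type does not contain $I$.

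Let $J$ be a nonempty subset of an $I$-flat. After translating $z$ by a member of $J$, the system $\Sigma(J,I)$ is as in Section~\ref{sec:box}. We take for $\mathcal B$ the family of sets of current frame variables of type $I$. Write $\calF_J$ for the $\sigma$-algebra generated by its factors. For $F\in L^\infty(\calF_J)$, let $\widetilde F$ be as in Lemma~\ref{lem:decomp}.

Let $(S,I')$ be admissible with $I\subseteq I'$. Let $J_1,\dots,J_m$ be the nonempty intersections of $S$ with $I$-flats. If $m\ge2$, then $S$ is a copy. In that case we translate $z$ and take $nr$ as the variable, so that the positions become $P_1,\dots,P_k$.

A monomial for $J_a$ has the same integral in $\Sigma(S,I')$ as in $\Sigma(J_a,I)$. Indeed, the weights with $i\notin I$ can be deleted by Lemma~\ref{lem:rules}(iii), since each $B\in\mathcal B$ contains a variable $t_c$ with $v_{c,i}\ne0$. The other superfluous weights occur only when $m\ge2$, and they can be deleted by Lemma~\ref{lem:delete}. The same reasoning applies after lifting along $\bv$ or doubling $E_0$. So we may regard $L^\infty(\calF_{J_a})$ as a space of functions on each of these systems.

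\begin{lemma}\label{lem:key}
Let $F_a\in L^\infty(\calF_{J_a})$ for $a\in[m]$. Let $G$ be a product of bounded functions, each of which omits a variable of $E_0$. Then, in $\Sigma(S,I')$,
\[
\int G\prod_aF_a=\int G\prod_a\widetilde F_a.
\]
\end{lemma}

\begin{proof}
By multilinearity and Lemma~\ref{lem:decomp}, it is enough to show that the left side vanishes when $\|F_1^{\bv}\|_E=0$. By Lemma~\ref{lem:rules}(ii), it is enough that $\int\prod_a\Delta_{E_0}F_a=0$. The variables in the sets $B\in\mathcal B$ have not been doubled. So the weights with $i\notin I$ can again be deleted. In the system that belongs to $J_1$ we have $\|\Delta_{E_0}F_1\|_{\bv}=0$. If $m=1$, the integral vanishes by Lemma~\ref{lem:rules}(ii). If $m\ge2$, it vanishes by Proposition~\ref{prop:flats}, with the frame variables and their copies passive.
\end{proof}

We can now construct the model. Fix $\eta>0$. Consider each subset $J$ of an $I$-flat, and each function $F$ that is the indicator of an assignment of values to the given labels of type $I$ at the points of $J$. There are finitely many such pairs.

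The function $\widetilde F^{\bv}$ is $\calK_E$-measurable. So there is a finite set $\mathcal G$ of labels in the next frame, each omitting a set $B\cup\{t\}$ with $B\in\mathcal B$ and $t\in E$, such that for every pair $(J,F)$
\begin{equation}\label{eq:approx}
\|\widetilde F^{\bv}-\Phi_F\|_2\le\eta.
\end{equation}
Here $\Phi_F$ is some $[0,1]$-valued function of the values of the labels in $\mathcal G$ at the points of $J$. The types of these labels are proper subsets of $I$.

Let $\overline J$ be the $I$-flat containing $J$. Let $\Psi_F$ be the conditional expectation of $F^{\bv}$, in $\Sigma(\overline J,I)$, given the values of the labels in $\mathcal G$ at all points of $\overline J$. Since $\|(F-\widetilde F)^{\bv}\|_E=0$, Lemma~\ref{lem:rules}(ii) shows that $\Psi_F$ is also the conditional expectation of $\widetilde F^{\bv}$. Thus
\begin{equation}\label{eq:approx2}
\|\Psi_F-\Phi_F\|_2\le\eta.
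\end{equation}

By induction, there is a model for $\mathcal G$ together with the lifts of the given labels of types other than $I$. Sample from it. Then, independently for each $I$-flat $\overline J$, sample the labels of type $I$ on $\overline J$ from their conditional law in $\Sigma(\overline J,I)$, given the values of $\mathcal G$ on $\overline J$.

Let $(S,I')$ be admissible. If $I\not\subseteq I'$, no label of type $I$ is involved, and the law is correct. Otherwise, an assignment of values to the given labels on $S$ has indicator $G\prod_aF_a$, where $F_a$ concerns the labels of type $I$ on $J_a$, and $G$ concerns the others. Writing $\E_Y$ for expectation in the model, the probability of this assignment is
\begin{align*}
\E_YG\prod_a\Psi_{F_a}&=\E_YG\prod_a\Phi_{F_a}+O(\eta)=\int G^{\bv}\prod_a\Phi_{F_a}+O(\eta)\\
&=\int G\prod_a\widetilde F_a+O(\eta)=\int G\prod_aF_a+O(\eta).
\end{align*}
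The first equality uses \eqref{eq:approx2} and the admissibility of each $(\overline{J_a},I)$. The second uses the admissibility of $(S,I')$. The third is \eqref{eq:approx}, and the last is Lemma~\ref{lem:key}.

Now forget $\mathcal G$ and let $\eta\to0$. The laws we have constructed live on a fixed finite set, so a subsequence converges. Its limit is a model. This proves Lemma~\ref{lem:model}.

\subsection{The number of weights}\label{sec:C0}
It remains to check that one value of $C_0$ serves for all $K$ and $\delta$.

Each use of Lemma~\ref{lem:rules}, \ref{lem:elim}, \ref{lem:delete} or~\ref{lem:dens} needs a number of weights that is bounded in terms of three things: the number present at the start, the number of variables to be doubled, and, in Section~\ref{sec:pet}, the set of positions of the terms. It does not depend on the number of factors in a monomial, or on the number of other variables.

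The lists $\bv_I$, the frames, and the patterns of Section~\ref{sec:control} are constructed from $P_1,\dots,P_k$ alone. The recursion in Proposition~\ref{prop:single} has bounded depth. In Proposition~\ref{prop:conc} the number $m_2$ of blocks is not bounded, but it does not affect the number of weights, and at most $m_1$ blocks are doubled at a time. In this section, an admissible pair has at most $\max(d,\kappa)$ weights. The results of Section~\ref{sec:pet} are used here only for copies, which were reduced to $P_1,\dots,P_k$.

Hence the number of weights in every average, including those in the proof of Proposition~\ref{prop:comparison}, is at most a constant $C_0$ depending only on $P_1,\dots,P_k$. This completes the proof of Proposition~\ref{prop:model}, and of Theorem~\ref{thm:main}. \qed

\end{document}
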